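\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Alph{mainThm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Obar}{\overline{\cO}{}^\times}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sp}{\mathrm{Sp}}
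\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\av}{av}

\title[The Selmer group of a pair of elliptic curves]{On the vanishing of the Bloch--Kato Selmer group of a pair of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_1$ and $E_2$ be elliptic curves over $\mathbf{Q}$ that are not isogenous over $\overline{\mathbf{Q}}$ and do not both have complex multiplication. We show that the Bloch--Kato Selmer group of $\mathrm{Hom}(V_pE_1,V_pE_2)$ is zero for every prime $p$. Consequently, the rank part of the Bloch--Kato conjecture holds for the Rankin--Selberg $L$-function of $E_1$ and $E_2$ at $s=1$ and $s=2$. Nothing is assumed about the reduction of the curves at any prime, about their residual representations, or about $p$-adic $L$-values. The proof attaches a paramodular form to a Selmer class and studies its Fourier coefficients by means of Heegner points in an anticyclotomic tower.
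\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and notation}
Let $p$ be any prime number. Let $E_1,E_2$ be elliptic curves over $\Q$ of conductors $N_1,N_2$, and put $N=N_1N_2$ and $X=E_1\times E_2$. Write $T_i$ for the $p$-adic Tate module of $E_i$ and $V_i=T_i\otimes\Q_p$. We study the representations
\[
V=\Hom(V_1,V_2),\qquad M=V_1\otimes V_2 .
\]
The Weil pairing $e$ on $V_2$ identifies $V$ with $M^*(1)$. We assume throughout that
\begin{gather}
E_1\text{ and }E_2\text{ are not isogenous over }\Qbar;\tag{Isog.}\label{isog}\\
E_1\text{ does not have complex multiplication}.\tag{CM}\label{cm}
\end{gather}
Since $V\simeq M(-1)$ is symmetric in the two curves, it does not matter which of them appears in \eqref{cm}. For a number field $F$ and a finite set of places $\Sigma$, the Galois group of the maximal extension unramified outside $\Sigma$ and $\infty$ is denoted by $G_{F,\Sigma}$. Points of $E_i$ are identified with their Kummer classes when no confusion can arise.

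\subsection{Background}
The Rankin--Selberg $L$-function $L(E_1\times E_2,s)$ has centre $s=3/2$ and no critical values. It is non-zero at $s=2$ by \cite{Sh}, and so it has a simple zero at $s=1$. The conjecture of Bloch and Kato \cite{BK} therefore predicts that $H^1_f(\Q,V)=0$ and that $H^1_f(\Q,M)$ is a line.

For $E_1=E_2$ the question concerns the adjoint Selmer group. Flach \cite{Fl92} bounded that group using modular units on Hecke correspondences, and its vanishing is now known in great generality by automorphy lifting methods; see Newton--Thorne \cite{NT}. For two different curves, Lei--Loeffler--Zerbes \cite{LLZ} constructed the Euler system of Beilinson--Flach elements. They proved that the strict Selmer group is finite, under hypotheses on $p$ and on the Galois images, provided that a $p$-adic Rankin--Selberg $L$-value is non-zero \cite[Theorem 7.4.2]{LLZ}. For forms of different weights, explicit reciprocity laws replace this proviso by a condition on a critical complex $L$-value \cite{KLZ,LZ}. For two elliptic curves there is no such value, and the non-vanishing of the $p$-adic one is not known in general.

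\subsection{Main result}

\begin{mainThm}\label{main}
Assume \eqref{isog} and \eqref{cm}. For every prime $p$, we have:
\begin{enumerate}
\item $H^1_f(\Q,V)=0$;
\item $\dim H^1_f(\Q,M)=1=\ord_{s=1}L(E_1\times E_2,s)$;
\item for every finite set $\Sigma$ containing the primes dividing $pN$, the localization map $H^2(G_{\Q,\Sigma},M)\to\bigoplus_{\ell\in\Sigma}H^2(\Q_\ell,M)$ is injective.
\end{enumerate}
\end{mainThm}

\begin{rem}
The conductors may have common factors, and $p$ may be $2$, an Eisenstein prime, or a prime of bad reduction. The delicate primes are those where the Weil--Deligne representations of the two curves admit a non-zero homomorphism, for instance a common prime of split multiplicative reduction. At such a prime a Selmer class can pair non-trivially with vertical cycles. These primes, including $p$ itself, are dealt with in \S\S\ref{sec:local}--\ref{sec:hecke}. We do not treat pairs of CM curves or pairs of twists, and we do not prove that the line in (2) is spanned by the Beilinson--Flach class.
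\end{rem}

\subsection{Strategy of proof}
A class $c\in H^1_f(\Q,V)$ is an extension of $V_1$ by $V_2$. In \S\ref{sec:selmer} we attach to it a pairing $\vartheta$ on $E_1(\Qbar)\times E_2(\Qbar)$, which is a version of Flach's generalized Cassels--Tate pairing \cite{Fl90}. In \S\ref{sec:local} we show that $\vartheta$ respects rational equivalence on curves in $X$, up to explicit local terms. Away from $p$, these terms are of the kind studied by Betts--Dogra \cite{BD}.

In \S\S\ref{sec:hecke}--\ref{sec:para} we evaluate the corrected pairing on special zero-cycles of $Y_0(N_1)\times Y_0(N_2)$ and obtain a Siegel modular form. Here we follow the approach of W.~Zhang and Bruinier--Westerholt-Raum to Kudla's modularity conjecture; see \cite{BR}, and \cite{HM} for integral models. We choose cycles of paramodular level, as in the theta lifts of \cite{JR}. These cycles are intersections of Cartier divisors in every characteristic, and this is what controls the local terms. The relevant Fourier coefficients are those of a form of Yoshida type, and they vanish for the same reason that there are no holomorphic paramodular Yoshida lifts (\textit{cf.}~\cite{SS}). Thus $\vartheta$ vanishes on pairs of Heegner points.

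In \S\ref{sec:koly} we show that this forces $c=0$. We start from a layer of an anticyclotomic tower where both curves have a Heegner point of infinite order in a suitable eigenspace. We then apply Kolyvagin's derivative at primes that are Kolyvagin primes for $E_2$ but not for $E_1$.

\section{Selmer groups}\label{sec:selmer}

Let $F$ be a finite extension of $\Q_\ell$. If $\ell=p$, put $B=B_{\rm cris}^{\varphi=1}$ and let $H^1_e\subset H^1_f\subset H^1_g$ be as in \cite[\S3]{BK}. If $\ell\ne p$, put $B=\Q_p$, $H^1_e=0$ and $H^1_g=H^1$, let $H^1_f$ be the unramified subspace, and regard every representation as de Rham. In both cases $H^1_e(F,Y)$ is the kernel of $H^1(F,Y)\to H^1(F,Y\otimes B)$. We use the following facts from \textit{loc.~cit.}
\begin{enumerate}
\item[(L1)] $H^1_e(F,V_i)=H^1_g(F,V_i)$, and this space is spanned by the points of $E_i(F)$.
\item[(L2)] If $Y$ is de Rham, then $H^1_e(F,Y)^\perp=H^1_g(F,Y^*(1))$ and $H^1_f(F,Y)^\perp=H^1_f(F,Y^*(1))$.
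\item[(L3)] If $0\to Y'\to Y\to Y''\to0$ is an exact sequence of de Rham representations, then $H^1_e(F,Y)\to H^1_e(F,Y'')$ is onto, and the preimage of $H^1_g(F,Y)$ in $H^1(F,Y')$ is $H^1_g(F,Y')$.
\end{enumerate}
In (L3), the first claim holds because $H^1_e$ is the image of the exponential map, and the second because the sequence splits over $B_{\rm dR}$.

From now on we fix $c\in H^1_f(\Q,V)$. After scaling, it is represented by a cocycle with values in $\Hom(T_1,T_2)$, unramified outside $pN$. Let $W=T_2\oplus T_1$ with the action $g(w_2,w_1)=(gw_2+c(g)gw_1,gw_1)$. This is an extension of $T_1$ by $T_2$, and $W\otimes\Q_p$ is de Rham.

Now let $F$ be a totally imaginary number field, and let $\Sigma$ be a finite set of finite places containing those above $pN$. A \emph{lifted class} is a family $\mathbf{x}=(x,(\tilde x_v)_{v\in\Sigma})$, where $x\in H^1(G_{F,\Sigma},T_1)$ and $\tilde x_v\in H^1(F_v,W)$ lifts the localization of $x$. Represent $\tilde x_v$ by a cocycle $(\xi_v,x)$, so that $d\xi_v=-c\cup x$. The cocycle $c\cup x$ and its local trivializations $-\xi_v$ define a class
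\[
\Delta(\mathbf{x})\in H^2_c(G_{F,\Sigma},T_2).
\]
It does not depend on the representatives, since $H^0(F_v,T_1)=0$. The map $\Delta$ is a connecting homomorphism, so it commutes with restriction, corestriction and isomorphisms of fields. Its kernel consists of the families coming from $H^1(G_{F,\Sigma},W)$.

Let $y\in H^1(G_{F,\Sigma},T_2)$. As $H^3(G_{F,\Sigma},\Z_p(1))=0$, there is a cochain $\eta$ with $d\eta=c\cup x\cup y$. With a suitable choice of sign, the Poitou--Tate pairing is given by
\begin{equation}\label{eq:cochain}
\langle\Delta(\mathbf{x}),y\rangle=\sum_{v\in\Sigma}\inv_v(\xi_v\cup y+\eta).
\end{equation}
If $x=0$, then $\tilde x_v\in H^1(F_v,T_2)$, and this is the sum of the local pairings $\langle\tilde x_v,y\rangle_v$. All of this remains valid after extending scalars, and $y$ may be taken modulo $p^m$.

Let $x\in H^1_f(F,V_1)$ and $y\in H^1_f(F,V_2)$. By (L1) and (L3) we can choose lifts $\tilde x_v\in H^1_g(F_v,W\otimes\Q_p)$, unique up to $H^1_f(F_v,V_2)$. Hence $t_F(x,y)=\langle\Delta(\mathbf{x}),y\rangle$ is well defined. It does not depend on $\Sigma$, as an additional place contributes an unramified $2$-cocycle to \eqref{eq:cochain}. The formula
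\[
\vartheta(P,Q)=t_F(P,Q)/[F:\Q]\qquad(P\in E_1(F),\ Q\in E_2(F))
\]
therefore defines a bi-additive, $G_\Q$-invariant function $\vartheta\colon X(\Qbar)\to\Q_p$.

\begin{lem}\label{lem:lift}
If $t_F(x,y)=0$ for all $y\in H^1_f(F,V_2)$, then $x$ lifts to a class in $H^1(G_{F,\Sigma},W\otimes\Q_p)$ that lies in $H^1_g$ at every place.
\end{lem}
\begin{proof}
The functional $\langle\Delta(\mathbf{x}),\cdot\rangle$ on $H^1(G_{F,\Sigma},V_2)$ kills $H^1_f(F,V_2)$. By (L2) it equals $\sum_v\langle u_v,\cdot\rangle_v$ for some $u_v\in H^1_f(F_v,V_2)$. After replacing $\tilde x_v$ by $\tilde x_v-u_v$, we have $\Delta(\mathbf{x})=0$ by Poitou--Tate duality.
\end{proof}

\section{A reciprocity law}\label{sec:local}

\subsection{The local terms}
By a \emph{curve over $X$} we mean a smooth projective connected curve $C$ with a morphism $f=(f_1,f_2)\colon C\to X$ such that $f_1$ is not constant. Let $h$ be a non-zero rational function on $C$. Choose a finite set $D=\{0,P_1,\dots,P_k\}\subset E_1$ containing the image of the support of $\dv h$. We work over a field $F$ of characteristic zero over which $C$, $f$, $h$ and the points of $f_1^{-1}(D)$ are defined. Put
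\[
U=E_1\smallsetminus D,\qquad Q_i=\sum_{f_1(z)=P_i}\ord_z(h)f_2(z)\in E_2(F).
\]
The representation $\widetilde V_1=H^1(U_{\overline F},\Q_p(1))$ is the extension of $\Q_p^k$ by $V_1$ given by the Kummer classes of the $P_i$. So $\widetilde M=\widetilde V_1\otimes V_2$ is an extension of $V_2^k$ by $M$.

Push the unit $h$ forward along the finite map $f_1^{-1}(U)\to U\times E_2$. This gives an element of $H^3_{\mathcal M}(U\times E_2,\Q(2))$. Take the part of its \'etale realization that is odd under $[-1]$ on $E_2$. The odd part of the geometric cohomology is $\widetilde M$ in degree $2$ and zero in degree $3$, so we obtain a class
\[
\alpha\in H^1(F,\widetilde M).
\]
Taking residues along $P_i\times E_2$ shows that $\alpha$ maps to $(Q_i)\in H^1(F,V_2)^k$, up to a universal sign which we absorb into $\alpha$.

Suppose that $F$ is a finite extension of $\Q_\ell$. \'Etale regulators of arbitrary varieties take values in $H^1_g$ by \cite[Theorem B]{NN}. By (L1) and (L3) we can therefore write
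\begin{equation}\label{eq:alpha}
\alpha=\alpha_e+\alpha_0,\qquad \alpha_e\in H^1_e(F,\widetilde M),\quad \alpha_0\in H^1_g(F,M).
\end{equation}
Let $x_i$ be a Kummer cocycle of $P_i$, and let $(\xi_i,x_i)$ be a lift to $H^1_g(F,W\otimes\Q_p)$. These lifts define a de Rham extension of $\Q_p^k$ by $W\otimes\Q_p$. The same representation is an extension of $\widetilde V_1$ by $V_2$, and as such it has the cocycle
\[
\tilde c=\bigl(c,(\xi_i-cx_i)_i\bigr)\quad\text{with values in}\quad\Hom(\widetilde V_1,V_2)=\widetilde M^*(1),
\]
where $cx_i$ is the pointwise product. Thus $\tilde c\in H^1_g$, and $\langle\tilde c,\alpha\rangle=\langle c,\alpha_0\rangle$ by (L2). It follows that
\[
\lambda_\ell(C,h)=\langle c,\alpha_0\rangle/[F:\Q_\ell]
\]
does not depend on the decomposition \eqref{eq:alpha}. By functoriality it does not depend on $D$ or $F$ either.

Below, $\av_\iota$ denotes the average over the embeddings $\iota$ into $\Qbar_\ell$ of a number field over which all the data are defined.

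\begin{prop}\label{prop:recip}
If $C$ and $h$ are defined over $\Qbar$, then
\[
\sum_z\ord_z(h)\,\vartheta(f(z))=\sum_\ell\av_\iota\lambda_\ell(\iota C,\iota h).
\]
\end{prop}
\begin{proof}
Take $F$ to be a large number field and $\Sigma$ so large that $\alpha$ is unramified outside $\Sigma$. Write $\alpha$ as a cocycle $(\varepsilon,(y_i))$. Then $y_i$ represents $Q_i$ and $d\varepsilon=-\sum x_i\cup y_i$. So we may compute $\sum_it_F(P_i,Q_i)$ from \eqref{eq:cochain} with $\eta=c\cup\varepsilon$. The term at $v$ is the invariant of the cocycle $\sum_i\xi_{i,v}\cup y_i+c\cup\varepsilon$. Expanding the cup product shows that this cocycle is $\tilde c_v\cup\alpha$. It remains to divide by $[F:\Q]$.
\end{proof}

\subsection{Torsors attached to the special fibre}\label{sec:torsors}
Fix $\ell$, possibly equal to $p$, and let $v$ be the valuation of $\Qbar_\ell$ with $v(\ell)=1$. Let $F/\Q_\ell$ be finite, with uniformizer $\varpi$. We take $F$ so large that each $E_i$ has good or split multiplicative reduction, and that all homomorphisms between the reductions are defined over the residue field. It will be enlarged when necessary. Let $\cX^0$ be the identity component of the N\'eron model of $X$.

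On a rigid space over $F$, let $\Obar=\cO^\times/(1+\cO^{\circ\circ})$; for this sheaf, see \cite{He}. A \emph{valuation} on an $\Obar$-torsor assigns to each local section $s$ a function $\nu(s)$ on points, with $\nu(us)=v(u)+\nu(s)$. A line bundle $\Theta$ on the reduced special fibre of a model defines an $\Obar$-torsor on the generic fibre. It has a valuation $\nu_\Theta$ that vanishes on the local generators of $\Theta$.

We define valued torsors $\theta_1,\dots,\theta_d$ on $X$ as follows.
\begin{enumerate}
\item[(a)] If both curves have good reduction, we take the torsors defined by the bundles $\Theta=(\psi\times1)^*\mathcal P$. Here $\mathcal P$ is the Poincar\'e bundle of the reduction $\overline E_2$, and $\psi$ runs through a basis of $\Hom(\overline E_1,\overline E_2)$.
\item[(b)] If $E_i=\mathbf{G}_m/q_i^{\Z}$ for both $i$, then $d=1$. Choose $a,b>0$ with $q_1^a/q_2^b\equiv1\pmod\varpi$. The torsor is the quotient of the trivial torsor on $\mathbf{G}_m^2$ by
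\[
(u_1,u_2,t)\sim(q_1u_1,u_2,tu_2^b)\sim(u_1,q_2u_2,tu_1^a),
\]
and its valuation is $\nu=v(t)-b\,v(u_1)v(u_2)/v(q_1)$.
\item[(c)] In the remaining case, $d=0$.
\end{enumerate}
In each case $d=\dim_{\Q_p}(V\otimes B)^{G_F}$. In (a) this is Tate's theorem on homomorphisms over finite fields, and in (b) and (c) it is read off from Frobenius and monodromy. Each of these torsors $\theta$ has two properties.
\begin{enumerate}
\item[(P1)] The valued torsor $(f_1,f_2)^*\theta$ is additive in $f_1$ and in $f_2$.
\item[(P2)] The torsor $\theta$ comes from a bundle $\Theta$ on a projective model $\cX$ containing $\cX^0$ as an open subscheme. The function $\nu-\nu_\Theta$ on $X(\Qbar_\ell)$ vanishes at the points reducing into $\cX^0$.
\end{enumerate}
Only (P2) in case (b) needs comment. On the rectangle $0\le v(u_i)\le v(q_i)$, replace the quadratic term of $\nu$ by $\min(a\,v(u_1),b\,v(u_2))$. The two functions agree on the boundary, and the new one is piecewise the valuation of a monomial. It therefore defines $\Theta$ on a toric blow-up of the product of the Weierstrass models, centred at the product of the two nodes.

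\begin{lem}\label{lem:j}
Let $f\colon C\to X$ be a morphism from a smooth projective connected curve over $\Qbar_\ell$. Some power $f^*\theta^{n}$ has a global section $s$. Up to an additive constant, the function $j_\theta=\nu(s)/n$ on $C$ is independent of $s$, compatible with pull-back, and additive in $f_1$ and in $f_2$.

On a regular model of $C$ mapping to $\cX$, the function $j_\Theta=\nu_\Theta(s)/n$ is given by $z\mapsto v(\varpi)\,(J\cdot\bar z)$ for $z\in C(F)$. Here $J$ is a vertical $\Q$-divisor with $J\cdot\Gamma=\deg(\Theta|_\Gamma)$ for every vertical curve $\Gamma$.
\end{lem}
\begin{proof}
The degree of $\Theta$ on the specialization of a $1$-cycle of $X_{\Qbar_\ell}$ defines a homomorphism from the Picard group to $\Z$. It factors through the N\'eron--Severi group, which by \eqref{isog} is generated by the two axes. It is zero on the axes. So $\Theta$ has total degree zero on the special fibre of our regular model, and $J$ exists by Zariski's lemma.

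A line bundle of multidegree zero on a curve over a finite field has finite order. Hence $\Theta^n$ is isomorphic to the restriction of $\cO(nJ)$ for some $n$, and this gives $s$. A global section of $\Obar$ defines a numerically trivial vertical divisor on a suitable model, so it has constant valuation. The remaining assertions follow from this and (P1).
\end{proof}

\subsection{Computation of the local terms}
Put $\lambda_\theta(C,h)=\sum_z\ord_z(h)j_\theta(z)$.

\begin{prop}\label{prop:local}
There are $b_1,\dots,b_d\in\Q_p$ such that $\lambda_\ell(C,h)=\sum_ib_i\lambda_{\theta_i}(C,h)$ for all pairs $(C,h)$ over $\Qbar_\ell$.
\end{prop}
\begin{proof}
\emph{Step 1: Chern classes.} We define a sheaf $\mathbb U$ and a map $c_1\colon H^1(\Obar)\to H^2(\mathbb U)$ compatible with the usual Chern class. If $\ell\ne p$, take $\mathbb U=\Q_p(1)$ and use the Kummer sequence of $\Obar$. If $\ell=p$, take $\mathbb U=\varprojlim_{u\mapsto u^p}(1+\widehat\cO^{\circ\circ})$ on the pro-\'etale site. There are exact sequences
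\[
0\to\mathbb U\to\varprojlim_{u\mapsto u^p}\widehat\cO^\times\to\Obar\to0,\qquad
0\to\Q_p(1)\to\mathbb U\xrightarrow{\ \log\ }\widehat\cO\to0,
\]
and $c_1$ is the connecting map of the first.

For $\ell=p$, the value of $\mathbb U$ on $\C_p$ is $\mathbf U=(B_{\rm cris}^+)^{\varphi=p}\subset B(1)$. If $Y$ is smooth and proper, then $H^i(Y_{\C_p},\Q_p)\otimes\C_p\simeq H^i(Y_{\C_p},\widehat\cO)$ by Scholze's primitive comparison theorem \cite[Theorem 5.1]{Sz}. The second sequence and the five lemma give
\[
H^i(Y_{\C_p},\Q_p)\otimes\mathbf U\simeq H^i(Y_{\C_p},\mathbb U).
\]
So for such $Y$, and for pairs of them, cohomology with coefficients in $\mathbb U$ is cohomology with coefficients in the Galois module $\mathbf U$. In particular, it admits cup products with $\Q_p$-classes, trace maps and the projection formula. The Kummer class $[\ell]$ is non-zero in $H^1(F,B(1))$, and the class of $u\in F^\times$ there is $v(u)[\ell]$. The last sentence is also true for $\ell\neq p$.

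\emph{Step 2: a formula for $\lambda_\theta$.} Each point of $D$ has a multiple that reduces to the identity. By (P1), a power of $\theta$ therefore has a section of valuation zero on $D\times E_2$, unique up to roots of unity. We obtain a relative class $c_1(\theta)\in H^2(X,D\times E_2;\mathbb U)$, which is odd under $[-1]$ on $E_2$. Its geometric part is an invariant $\tilde\theta$ of $\widetilde M^*(1)\otimes B$. This lifts an element $\bar\theta\in(V\otimes B)^{G_F}$ that is independent of $D$.

Pair $c_1(\theta)$ with the push-forward of $h$, with values in $H^1(F,B(1))$. Since $\alpha_e$ dies in $H^1(F,\widetilde M\otimes B)$, the result is $\pm\tilde\theta\cup\alpha=\pm\bar\theta\cup\alpha_0$. We can also compute it on $C$, by the projection formula. There $\theta^n$ is trivialized by $s$. At a point $z$ above $D$, the section $s$ differs from the chosen trivialization by an element of valuation $nj_\theta(z)$. So, up to sign, $f^*c_1(\theta)$ is the coboundary of $(j_\theta(z)[\ell])_z$. The coboundary is adjoint to the residue map, and $h$ has residue $\ord_z(h)$ at $z$. Hence
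\begin{equation}\label{eq:cup}
\bar\theta\cup\alpha_0=\pm\lambda_\theta(C,h)\,[\ell],
\end{equation}
with a universal sign.

\emph{Step 3: the $\bar\theta_i$ form a basis of $(V\otimes B)^{G_F}$.} By \eqref{eq:cup}, it is enough to show that the functions $\lambda_{\theta_i}$ are linearly independent over $\Q_p$.

In case (a), let $\psi'\colon\overline E_1\to\overline E_2$ be an isogeny. Choose a curve $C$ with a regular model having a component $\Gamma$ that maps onto the graph of $\psi'$. Choose $h$ of order one along $\Gamma$ and of order zero along the other components. As $J\cdot\dv h=0$, we get $\lambda_\theta(C,h)=-v(\varpi)\deg(\Theta|_\Gamma)$. This is a non-zero multiple, independent of $\psi$, of $\tr(\hat\psi\psi')$. The trace form is non-degenerate, so the claim follows.

In case (b), suppose that $\lambda_\theta=0$. Then $j_\theta$ induces a homomorphism on the Jacobian of every curve over $X$. It takes finitely many values on the points over each finite extension of $F$, by Lemma~\ref{lem:j}, so it is zero. Thus $j_\theta$ is constant. Now consider the curve on which the $x$-coordinates of the two Tate equations agree. Since $v(x(u_i))=v(u_i)$ when $v(u_i)$ is small and positive, this curve contains an annulus on which $v(u_1)=v(u_2)$ varies. There $j_\theta$ is piecewise quadratic with non-zero leading term, which is a contradiction.

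\emph{Step 4: if $\alpha_0\in H^1_g(F,M)$ and $\bar\theta_i\cup\alpha_0=0$ for all $i$, then $\langle c,\alpha_0\rangle=0$.} Suppose that $\ell\ne p$. Frobenius acts semisimply, so the unramified class $c$ is the cup product of an unramified character with an element of $V^{G_F}$. The claim follows from Step 3.

Suppose that $\ell=p$. Put $\mathbb D=D_{\rm st}(M)$, with monodromy operator $\mathsf N$. The extension $\alpha_0$ is de Rham, hence semistable. Let $\tilde1$ be a lift of $1$ to its $D_{\rm st}$. The class of $\mathsf N\tilde1$ in $\mathbb D/\mathsf N\mathbb D$ is fixed by $p\varphi$, and it vanishes if and only if $\alpha_0\in H^1_f$. Assume that it does not vanish. The $\varphi$-module $\mathbb D/\mathsf N\mathbb D$ is semisimple, so some morphism of $(\varphi,\mathsf N)$-modules $\mathbb D\to D_{\rm st}(\Q_p(1))$ is non-zero on $\mathsf N\tilde1$. Such a morphism is an element $\bar\theta$ of $(V\otimes B)^{G_F}$. The extension $\bar\theta\cup\alpha_0$ of $B$ by $B(1)$ then has non-zero monodromy, contrary to the hypothesis and Step 3. So $\alpha_0\in H^1_f$, and (L2) applies.

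Finally, take a finite $\Q_p$-linear combination of pairs $(C,h)$ that is killed by all the $\lambda_{\theta_i}$. Choose $F$ and $D$ that serve for all its terms. By \eqref{eq:cup} and Step 4, it is killed by $\lambda_\ell$. This proves the proposition.
\end{proof}

We write $j_\ell=\sum_ib_ij_{\theta_i}$.

\section{Hecke curves}\label{sec:hecke}

Let $\phi_i\colon X_0(N_i)\to E_i$ be a modular parametrization. We replace it by a multiple so that all cusps map to $0$; then $\phi_i\circ w_{N_i}=\pm\phi_i$. Let $\ell\mid N$. Over a large $F/\Q_\ell$, the normalized integral model of $X_0(N_i)$ is smooth away from the supersingular points \cite[Chapter 13]{KM}. Taking a further multiple, we arrange that this smooth locus maps to the identity component of the N\'eron model, for each $\ell\mid N$.

A point of $Y=Y_0(N_1)\times Y_0(N_2)$ is a pair of cyclic isogenies $\pi_i\colon A_i\to A_i'$ of degrees $N_i$. A \emph{Hecke curve} is the smooth compactification of a geometric component of the moduli space of such pairs together with an isogeny $A_2\to A_1$. It is a curve over $X$ by means of $\phi_1\times\phi_2$.

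\subsection{The local terms at ordinary points}
The next lemma is related to Scholl's integrality theorem for Beilinson's elements \cite{Sc}.

\begin{lem}\label{lem:ord}
Let $C$ be a Hecke curve over $\Qbar_\ell$, and let $\theta$ be one of the $\theta_i$. Then $j_\theta$ is constant on the set of points, cusps included, whose reduction is not supersingular. If $\ell\nmid N$, it is constant on $C$.
\end{lem}
\begin{proof}
We may pull back to a geometric component of $X(N')$, with $N'$ sufficiently divisible. By \cite[Chapter 13]{KM}, this curve has a normal model whose special fibre is a union of Igusa curves, and which is smooth away from the supersingular points. The smooth part maps to $\cX^0$. So $\Theta$ has degree zero on any exceptional curve above it, and $j_\theta$ takes a single value $j(I)$ on the points reducing to the non-supersingular part of a given Igusa curve $I$. If $\ell\nmid N$, the whole model maps to $\cX$, and $J$ is then determined by the numbers $j(I)$. It therefore suffices to show that $j(I)=j(I')$ for all $I$ and $I'$.

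By \eqref{isog} and Faltings' theorem, there is a prime $q\nmid\ell N'$ with $a_q(E_1)^2\ne a_q(E_2)^2$. The group $\SL_2(\Q_q)$ acts on the tower obtained by adding $q$-power level structures. By Igusa's irreducibility theorem, exactly one Igusa curve lies above $I$ at each level. So $\SL_2(\Q_q)$ permutes the finitely many $I$. It fixes each of them, since it has no proper subgroup of finite index.

By Lemma~\ref{lem:j}, the difference $j(I)-j(I')$ is thus an invariant bi-additive form on the groups generated by the translates of $f_1$ and of $f_2$. The Hecke operator of $\mathrm{diag}(q,q^{-1})$ is self-adjoint for this form, and it multiplies $f_i$ by $a_q(E_i)^2-q-1$. The two eigenvalues differ, so the form vanishes at $(f_1,f_2)$.
\end{proof}

On a Hecke curve $C$ we normalize $j_\theta$ and $j_\ell$ so that this constant is zero, and we write $j^C_\theta$ and $j^C_\ell$. For a Hecke curve over $\Qbar$ and $z\in C(\Qbar)$, put
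\[
\Phi_C(z)=\vartheta(f(z))-\sum_{\ell\mid N}\av_\iota j_\ell^{\iota C}(\iota z).
\]
Propositions~\ref{prop:recip} and \ref{prop:local} and Lemma~\ref{lem:ord} give the following.

\begin{cor}\label{cor:Phi}
The function $\Phi_C$ kills the cusps and all principal divisors. If $z$ has complex multiplication by a field in which all primes dividing $N$ split, then $\Phi_C(z)=\vartheta(f(z))$.
\end{cor}

\subsection{A symmetry of the local terms}
Let $n,m>0$ and $r$ be integers with $r^2<4Nnm$. Let $Z(n,r,m)$ classify the tuples $(\pi_1,\pi_2,\mu_1,\mu_2)$, where
\[
\mu_1\colon A_2\to A_1,\qquad \mu_2\colon A_2'\to A_1'
\]
are isogenies of degrees $n$ and $m$, and the endomorphism $\hat\mu_1\hat\pi_1\mu_2\pi_2$ of $A_2$ has trace $r$. In characteristic zero there are finitely many such tuples. In sums over $Z(n,r,m)$, each is weighted by the inverse of the order of its automorphism group. A tuple $z$ lies on the Hecke curve $C_1(z)$ defined by $\mu_1$, and on the Hecke curve $C_2(z)$ defined by $\hat\pi_1\mu_2\pi_2$. The two branches meet transversally.

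\begin{prop}\label{prop:sym}
We have $\sum_{z\in Z(n,r,m)}\Phi_{C_1(z)}(z)=\sum_{z\in Z(n,r,m)}\Phi_{C_2(z)}(z)$.
\end{prop}
\begin{proof}
The moduli problem is defined over $\Q$. So it suffices to prove the same identity over $\Qbar_\ell$ for each function $j_\theta$. The difference $j_\theta-j_\Theta$ is the pull-back of a function on $X$, so we may replace $j_\theta$ by $j_\Theta$. By (P2), the latter also vanishes at the non-supersingular points.

Add an auxiliary level structure prime to $\ell N$; this multiplies both sides by the same number. Let $\cY$ be the product of the two normalized integral models over $\cO_F$. Every tuple has complex multiplication, so it specializes to a point $y$ of the special fibre of $\cY$ together with isogenies $\mu_1,\mu_2$ at $y$. Fix $(y,\mu_1,\mu_2)$. We prove the identity for the tuples with this specialization.

Let $R$ be the henselian local ring of $\cY$ at $y$. In the deformation space of a pair of elliptic curves, the locus where a given isogeny lifts is cut out by one equation \cite[\S6.8]{KM}. Applying this to $(A_2,A_1)$ and to $(A_2',A_1')$, we obtain equations $g_1,g_2\in R$ for $\mu_1$ and $\mu_2$. Our tuples are the points of $g_1=g_2=0$ in characteristic zero.

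The locus $g_i=\varpi=0$ is a curve. At its generic points the elliptic curves have transcendental $j$-invariants. They are therefore ordinary, and the homomorphisms between them form a group of rank one. Since $r^2<4Nnm$, the isogenies $\mu_1$ and $\hat\pi_1\mu_2\pi_2$ are linearly independent. Hence $g_1=g_2=\varpi=0$ is just the closed point $y$.

Choose a normal scheme $\cY'$, proper and birational over $\operatorname{Spec}R$, on which $\phi_1\times\phi_2$ extends to a morphism to $\cX$. We may take $\cY'\to\operatorname{Spec}R$ to be an isomorphism over the generic fibre and over the locus where both factors are ordinary. For a $1$-cycle on $\cY'$, let $\delta$ denote the degree of $\Theta$ on the part of the cycle lying over $y$.

Let $S$ be a horizontal component of $g_1=0$ in $\cY'$, and let $\tilde S$ be a sufficiently fine resolution of $S$. Pull back to $\tilde S$ the divisor $J$ of Lemma~\ref{lem:j} for the Hecke curve of $\mu_1$. The vertical components of $\tilde S$ that do not lie over $y$ are ordinary. They occur neither in $J$, by our normalization, nor in $\dv g_2$. Write $\dv g_2=Z_h+Z_v$ on $\tilde S$, with $Z_h$ horizontal and $Z_v$ vertical. As $J$ is supported on complete curves, we have $J\cdot\dv g_2=0$, and so
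\[
J\cdot Z_h=-J\cdot Z_v=-\deg(\Theta|_{Z_v})=-\delta(\dv_Sg_2).
\]
Thus the sum of $j_\Theta^{C_1(z)}(z)$ over our tuples is $-v(\varpi)\sum_S\delta(\dv_Sg_2)$. The same formula, with $g_1$ and $g_2$ exchanged, holds for $C_2$.

To compare the two, we use the relation $\sum_S\dv_S(\partial_S\{g_1,g_2\})=0$, where $S$ runs through all prime divisors of $\cY'$ and $\partial_S$ is the tame symbol. Apply $\delta$. The horizontal divisors contribute the difference of our two sums, up to the factor $\pm v(\varpi)$. A vertical divisor with non-trivial tame symbol maps into $g_1g_2=\varpi=0$. It cannot dominate a component of this curve, because $\cY'\to\operatorname{Spec}R$ is an isomorphism at the generic points of the curve. So it is a complete surface lying over $y$, and $\Theta$ has degree zero on its principal divisors. The two sums are therefore equal.
\end{proof}

\section{Vanishing of $\vartheta$ on Heegner points}\label{sec:para}

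In this section we fix an embedding of fields $\Q_p\hookrightarrow\C$. Put
\[
a(n,r,m)=\sum_{z\in Z(n,r,m)}\Phi_{C_2(z)}(z),\qquad
\cF=\sum_{n,r,m}a(n,r,m)\exp\bigl(2\pi i(n\tau+r\zeta+Nm\tau')\bigr).
\]
The coefficient is understood to be zero unless $T=\left(\begin{smallmatrix}n&r/2\\ r/2&Nm\end{smallmatrix}\right)$ is positive definite.

\begin{prop}\label{prop:modular}
The series $\cF$ is a paramodular cusp form of weight $2$ and level $N$.
\end{prop}
\begin{proof}
We use two known theorems. The first is the Gross--Kohnen--Zagier theorem in the form due to Borcherds \cite{Bo}, complemented by \cite{Mc}. For an even lattice of signature $(1,2)$, the generating series of Heegner divisors, taken modulo cusps and principal divisors, is a modular form of weight $3/2$ for the Weil representation of the lattice.

The second is the main theorem of Aoki--Ibukiyama--Poor \cite{AIP}, which holds for every level $N$. Suppose that for each $m$ the numbers $a(n,r,m)$ are the coefficients of a Jacobi form of weight $2$ and index $Nm$, and that $a(n,r,m)=\epsilon\,a(m,-r,n)$ for a fixed sign $\epsilon$. Then $\cF$ converges and is a paramodular form.

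We check these two conditions. Let $\Lambda=M_2(\Z)$ with the quadratic form $\det$. It is even and unimodular of signature $(2,2)$, and $\Gamma=\Gamma_0(N_1)\times\Gamma_0(N_2)$ acts on it. Under the complex uniformization, $\mu_1$ becomes a vector $x_1\in\Lambda$, and $\hat\pi_1\mu_2\pi_2$ becomes a vector $x_2$ in a $\Gamma$-stable sublattice $\Lambda'$, equal to $\Lambda$ away from $N$. The cycle $Z(n,r,m)$ is the set of $\Gamma$-orbits of pairs $(x_1,x_2)\in\Lambda\times\Lambda'$ with moment matrix $T$.

For fixed $m$, there are finitely many orbits of vectors $x_2$. Each gives a Hecke curve $C$, which is a modular curve for the lattice $\Lambda\cap x_2^\perp$. Decompose $x_1$ along $x_2^\perp\oplus\Q x_2$. The contribution of $x_2$ to the $m$-th coefficient of $\cF$ is then $\sum_\gamma G_\gamma(\tau)\Theta_\gamma(\tau,\zeta)$. Here $\gamma$ runs through the discriminant group of $\Lambda\cap x_2^\perp$, the series $G_\gamma$ is obtained by applying $\Phi_C$ to Heegner divisors, and $\Theta_\gamma$ is the Jacobi theta series of the matching coset of $\Lambda\cap\Q x_2$. By Corollary~\ref{cor:Phi}, Borcherds' theorem applies to $(G_\gamma)$. As $\Lambda$ is unimodular, the two Weil representations are dual, and the sum is a Jacobi form of weight $2$ and index $Nm$.

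The involution $w_{N_1}\times w_{N_2}$ exchanges $\mu_1$ and $\mu_2$. It maps $Z(n,r,m)$ to $Z(m,r,n)$, and it exchanges the curves $C_1(z)$ and $C_2(z)$. By bi-additivity it multiplies $\Phi$ by a fixed sign $\epsilon$. Proposition~\ref{prop:sym} now gives $a(n,r,m)=\epsilon\,a(m,r,n)$. Replacing $\mu_1$ by $-\mu_1$ changes the sign of $r$, so the second condition holds.

Finally, the closure of every one-dimensional cusp of the paramodular group contains the standard zero-dimensional cusp \cite{PY}. Since only positive definite $T$ occur, $\cF$ is cuspidal.
\end{proof}

Let $\cT$ be the set of positive definite rational matrices $T$ such that every prime dividing $N$ splits in $\Q(\sqrt{-\det T})$.

\begin{lem}\label{lem:yoshida}
Let $\cF'$ be a paramodular cusp form of weight $2$ and level $N$. Suppose that it is an eigenform of the spherical Hecke algebra of $\Sp_4(\Q_q)$ for almost all $q$, and that its partial standard $L$-function has a pole at $s=1$. Then its Fourier coefficients vanish on $\cT$.
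\end{lem}
\begin{proof}
Let $\Pi$ be an irreducible constituent of the cuspidal representation of $\Sp_4(\mathbf A)$ generated by $\cF'$. By Kudla--Rallis \cite[Theorem 7.2.5]{KR}, the pole implies that $\Pi$ has a non-zero theta lift to the orthogonal group of some four-dimensional quadratic space $\mathbb V$ of square discriminant.

Suppose that $\mathbb V$ is split. The Weil representation then has a model on functions of a pair of vectors in the standard symplectic space, in which $\Sp_4$ acts linearly. The theta lift unfolds into periods of $\Pi$ over the stabilizers of rational pairs. If the pair spans a totally isotropic subspace, the period vanishes by cuspidality. Otherwise the stabilizer is conjugate to $\SL_2\times1$. Since $\cF'$ is holomorphic, the subgroup $\SO(2)\times1$ acts on $\Pi_\infty$ with weights at least $2$, and this period vanishes too. So the lift is zero, a contradiction.

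Hence $\mathbb V$ is similar to the norm form of a division algebra, and it is anisotropic at some prime $\ell$. After changing the sign of $\mathbb V$ if necessary, $\Pi_\ell$ is a quotient of the Weil representation on $\mathcal S(\mathbb V_\ell^2)$. The vectors of integral norm in $\mathbb V_\ell$ form a lattice that is strictly smaller than its dual. So this representation has no $\Sp_4(\Z_\ell)$-fixed vector, and $\ell\mid N$. A matrix $T\in\cT$ is then isotropic over $\Q_\ell$, so it is not represented by $\mathbb V_\ell$. The corresponding twisted Jacquet module of $\mathcal S(\mathbb V_\ell^2)$ is therefore zero, and so is the $T$-th Fourier coefficient of every form in $\Pi$.
\end{proof}

\begin{prop}\label{prop:vanish}
If $T\in\cT$, then $\sum_{z\in Z(n,r,m)}\vartheta(f(z))=0$.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:Phi}, the sum is $a(n,r,m)$. The surface $Y$ is a Shimura variety for the spinor similitude group of $\Lambda\otimes\Q$. In Kudla's notation \cite{Ku}, the cycle $Z(n,r,m)$ is the weighted special cycle $Z(T,\varphi_0)$, where $\varphi_0$ is the characteristic function of the closure of $\Lambda\times\Lambda'$.

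Let $q\nmid2N$ and $g\in\Sp_4(\Q_q)$. For $T\in\cT$, the $T$-th Fourier coefficient of the translate of $\cF$ by $g$ is the value of $\vartheta\circ(\phi_1\times\phi_2)$ on $Z(T,\omega(g)\varphi_0)$, where $\omega$ is the Weil representation. Indeed, both quantities are right invariant under $\Sp_4(\Z_q)$, and they transform in the same way under the Siegel unipotent radical. This reduces us to a triangular element $\gamma\in\mathrm{GL}_2(\Z[1/q])$ of the Levi factor that preserves $\Lambda\times\Lambda'$ away from $q$. Both quantities are then the same multiple of the coefficient of $\cF$ at ${}^t\gamma T\gamma$, which lies in $\cT$.

We now use the Eichler commutation relation of Howe and Rallis \cite{Ho,Ra}. It states that a spherical Hecke operator $t$ of $\Sp_4(\Q_q)$ satisfies $\omega(t)\varphi_0=\Psi(t)\varphi_0$, where $\Psi$ is the homomorphism to the spherical Hecke algebra of $\SO(\Lambda\otimes\Q_q)$ dual to $\SO_4(\C)\subset\SO_5(\C)$. The operator $\Psi(t)$ acts on weighted cycles through Hecke correspondences of $Y$. As $\vartheta$ is bi-additive, $\vartheta\circ(\phi_1\times\phi_2)$ is an eigenfunction of these correspondences. Its parameter is the tensor product of the Satake parameters of $E_1$ and $E_2$.

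The cusp forms whose coefficients vanish on $\cT$ form a Hecke-stable subspace, and we have shown that $\cF$ is an eigenvector modulo this subspace. The Hecke action is semisimple. So $\cF$ is congruent either to zero or to an eigenform with partial standard $L$-function $\zeta(s)L(E_1\times E_2,s+1)$. This function has a pole at $s=1$, since $L(E_1\times E_2,2)\ne0$ by \cite{Sh}. We conclude by Lemma~\ref{lem:yoshida}.
\end{proof}

Fix an imaginary quadratic field $K$ of discriminant $d_K<-4$ in which all primes dividing $N$ split. If $E_2$ has complex multiplication, we take $K$ different from its CM field. Choose ideals $\fn_i\subset\cO_K$ of norm $N_i$ such that $\cO_K/\fn_1\fn_2$ is cyclic. For $b$ prime to $N$, let $\cO_b$ be the order of conductor $b$ and $K[b]$ its ring class field. With $A=\C/\cO_b$, define Heegner points over $K[b]$ by
\[
y_{1,b}=\phi_1(A\to A/A[\bar\fn_1]),\qquad y_{2,b}=\phi_2(A\to A/A[\fn_2]).
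\]

\begin{thm}\label{thm:heegner}
For all $b$ prime to $N$ and all $\sigma,\sigma'\in\Gal(K[b]/K)$, we have $\vartheta(\sigma y_{1,b},\sigma'y_{2,b})=0$.
\end{thm}
\begin{proof}
We may assume that $\sigma'=1$. Choose an ideal $\fa\subset\cO_b$ of prime norm $n\nmid Nbd_K$ such that $\sigma$ is the Artin symbol of $\bar\fa$. Write $\fa\fn_1\fn_2=\Z nN+\Z\rho$ with $\cO_b=\Z[\rho]$. Let $r$ be the trace of $\rho$ and $Nnm$ its norm. Then $r^2-4Nnm=b^2d_K$, so $r$ is prime to $nN$.

A tuple in $Z(n,r,m)$ gives an action of $\cO_b$ on $A_2$, with $\rho=\hat\mu_1\hat\pi_1\mu_2\pi_2$ and $\bar\rho=\hat\pi_2\hat\mu_2\pi_1\mu_1$. Since $r$ is prime to $nN$, the kernels of $\rho$ and $\bar\rho$ are cyclic at the primes dividing $nN$. Therefore
\[
\ker\pi_2=A_2[\fn_2],\qquad\ker\mu_1=A_2[\bar\fa],\qquad\ker(\pi_1\mu_1)=A_2[\bar\fa\bar\fn_1].
\]
Conversely, these formulas attach a tuple to every elliptic curve with an action of $\cO_b$. Such curves form one $G_\Q$-orbit for each conductor $b'\mid b$. So Proposition~\ref{prop:vanish} says that a linear combination, with positive rational coefficients, of the numbers $\vartheta(\sigma y_{1,b'},y_{2,b'})$ for $b'\mid b$ is zero. The theorem follows by induction on $b$.
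\end{proof}

\section{Kolyvagin classes and the proof of Theorem~\ref{main}}\label{sec:koly}

\subsection{Choice of an anticyclotomic character}
Fix an odd prime $q\nmid pNd_K$. Let $\chi$ be a character of the anticyclotomic $\Z_q$-extension of $K$, of large finite order and of conductor $b$. Put $H=K[b]$ and $\fo=\Z_p[\chi]$. From now on we extend scalars to $\fo$ without changing notation. Let
\[
x=\sum_{\sigma\in\Gal(H/K)}\chi(\sigma)^{-1}\sigma y_{1,b},\qquad y=\sum_{\sigma\in\Gal(H/K)}\chi(\sigma)\,\sigma y_{2,b}.
\]
By Cornut--Vatsal \cite[Theorem 1.5]{CV}, for each $i$ and each large order there is a character of that order at which $L'(E_i/K,\cdot,1)$ is non-zero. By the Gross--Zagier formula \cite[Theorem 1.1]{CST}, the corresponding component of the Heegner point has infinite order. All characters of a given order are Galois conjugate. So we may fix $\chi\neq1$ such that $x$ and $y$ both have infinite order.

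Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne} now shows that the $\chi^{-1}$-eigenspace of $H^1_f(H,V_2)$ is spanned by $y$. That theorem holds for every $p$. Its only hypothesis is that $E_2$ has no complex multiplication by a subfield of the field cut out by $\chi$, and this holds by the choice of $K$.

The pairing $t_H$ is Galois invariant, and $t_H(x,y)=0$ by Theorem~\ref{thm:heegner}. So $t_H(x,\cdot)=0$. By Lemma~\ref{lem:lift}, the class $x$ has a lift $\tilde x\in H^1(H,W\otimes\Q_p)$ that is unramified outside $pN$ and lies in $H^1_g$ everywhere. We may take it in the $\chi$-eigenspace.

Replacing $c$ by $p^kc$ replaces a lift $(\xi,x)$ by $(p^k\xi,x)$. Taking $k$ large, we may assume:
\begin{enumerate}
\item[(I1)] $\tilde x$ is a class in $H^1(H,W)$ lifting $x\in H^1(H,T_1)$, and $\Gal(H/K)$ acts on it by $\chi$;
\item[(I2)] for each place $v\mid pN$ of $H$, every point of $E_1(H_v)$ lifts to a class in $H^1(H_v,W)$ whose rational image lies in $H^1_g$.
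\end{enumerate}
We fix cocycles $\tilde x=(\xi,x)$ and $y$ on $G_H$.

For each prime of $H$ dividing $pN$, its norm to $K$ has a generator $\beta\in\cO_b$. Let $\Omega$ be the field generated over $H$ by $E_2[p^\infty]$ and by the $p$-power roots of these elements and their conjugates. It is Galois over $\Q$. Let $\tau$ be a complex conjugation. For $g\in G_\Q$, let $R_g$ be the characteristic polynomial of $g^2$ on $T_1$. Then $R_g(g^2)$ maps $W$ into $T_2$.

\subsection{The derivative}

\begin{prop}\label{prop:koly}
For every $g\in\tau G_\Omega$, we have
\[
\tr(g\mid V_1)\cdot e\bigl(R_g(g^2)\tilde x(g^2),\ g\,y(g^2)\bigr)=0.
\]
\end{prop}
\begin{proof}
Fix $m\ge1$. By Chebotarev's theorem, there is a prime $\ell\nmid pNbd_K$ with a Frobenius element $\Fr$ that agrees with $g$ on any prescribed finite Galois extension. So we may assume that the displayed expression has the same value modulo $p^m$ at $g$ and at $\Fr$. We may also assume that $\ell$ is inert in $K$, that $p^m$ divides $\ell+1$ and $a_2=a_\ell(E_2)$, and that each $\beta$ is a $p^m$-th power in $\mathbf F_{\ell^2}$. Put $a_1=a_\ell(E_1)$.

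We recall some facts on Heegner points; see \cite[\S3]{Gr}. The prime $\ell\cO_K$ splits completely in $H$. The extension $K[b\ell]/H$ has group $\mathbf F_{\ell^2}^\times/\mathbf F_\ell^\times$; it is totally ramified above $\ell$ and unramified elsewhere. The trace of $y_{i,b\ell}$ to $H$ is $a_iy_{i,b}$. Finally, $y_{i,b\ell}$ is congruent to the Frobenius image of $y_{i,b}$ at every prime above $\ell$.

Let $L/H$ be the subextension of degree $p^m$, and let $\sigma$ generate its Galois group. By the condition on the $\beta$, the primes dividing $pN$ split completely in $L/H$. Extend each element of $\Gal(H/K)$ to $K[b\ell]$, form the sums defining $x$ and $y$ with $y_{i,b\ell}$ in place of $y_{i,b}$, and take traces to $L$. This gives points $x_L$ and $y_L$ whose traces to $H$ are $a_1x$ and $a_2y$.

Put $P=\sum_{i=0}^{p^m-1}i\sigma^iy_L$ and $u=y_L-(a_2/p^m)y$. Then $(\sigma-1)P=p^mu$, and $u$ has trace zero. So $\sigma\mapsto u$ extends to a cocycle $\gamma\mapsto u_\gamma$ of $\Gal(L/H)$. Choose $P'$ with $p^mP'=P$. Kolyvagin's class $\kappa\in H^1(H,T_2/p^m)$ is given by
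\[
\kappa(\gamma)=(\gamma-1)P'-u_\gamma .
\]
Its restriction to $L$ is the Kummer class of $P$.

Lift $\sigma$ to the inertia group at the place of $\Fr$, and denote reduction by a bar. Then $\kappa(\sigma)$ reduces to $-\bar u$. The congruence for Heegner points and the relation $\Fr^2=a_2\Fr-\ell$ give
\[
\bar u=\frac{\ell+1}{p^m}\Fr\,\bar y-\frac{a_2}{p^m}\bar y,\qquad
y(\Fr^2)\equiv\frac{a_2}{p^m}\Fr\,\bar y-\frac{\ell+1}{p^m}\bar y .
\]
Since $\Fr^2\bar y=\bar y$, we conclude that
\begin{equation}\label{eq:residue}
\kappa(\sigma)\equiv\Fr\,y(\Fr^2)\pmod{p^m}.
\end{equation}

Let $\Sigma$ consist of the places above $pN\ell$. Complete $x_L$ to a lifted class $\mathbf x_L$, using (I2) above $pN$ and unramified lifts above $\ell$. By Theorem~\ref{thm:heegner}, we have $\langle\Delta(\mathbf x_L),P\rangle=t_L(x_L,P)=0$ in $\fo$. Reducing modulo $p^m$ and corestricting to $H$, we get $\langle\Delta(\mathrm{cor}\,\mathbf x_L),\kappa\rangle=0$.

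Subtract from $\mathrm{cor}\,\mathbf x_L$ the lifted class defined by $a_1\tilde x$. This does not change $\Delta$, and it leaves a family $(0,(w_v))$ with $w_v\in H^1(H_v,T_2)$. Hence
\begin{equation}\label{eq:sum}
\sum_{v\in\Sigma}\langle w_v,\kappa\rangle_v=0\quad\text{in }\fo/p^m.
\end{equation}
If $v\mid pN$, then $w_v$ is a Kummer class by (L1) and (L3). So is the localization of $\kappa$, because $v$ splits in $L$. These places contribute zero.

Let $v\mid\ell$ be the place of $\Fr$. As $L/H$ is totally ramified at $v$, the corestriction of an unramified class is $p^m$ times an unramified class. So $w_v$ is unramified, and
\[
w_v(\Fr^2)\equiv-a_1\tilde x(\Fr^2)\mod p^mW+(\Fr^2-1)W.
\]
Apply $R_\Fr(\Fr^2)$. Since $\Fr^2$ acts trivially on $T_2/p^m$, we obtain
\[
R_\Fr(1)\,w_v(\Fr^2)\equiv-a_1R_\Fr(\Fr^2)\tilde x(\Fr^2)\pmod{p^mT_2}.
\]
The local pairing $\langle w_v,\kappa\rangle_v$ is $\pm e(w_v(\Fr^2),\kappa(\sigma))$, where $\mu_{p^m}$ is trivialized by the value of the tame character at $\sigma$. By \eqref{eq:residue},
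\[
R_\Fr(1)\langle w_v,\kappa\rangle_v=\pm a_1\,e\bigl(R_\Fr(\Fr^2)\tilde x(\Fr^2),\ \Fr\,y(\Fr^2)\bigr).
\]

The other places above $\ell$ are the conjugates of $v$ under $G_K$. The extension $L/K$ is abelian, and $G_K$ acts on the classes $\tilde x$ and $y$ by inverse characters. So the right-hand side takes the same value at all $[H:K]$ of these places. By \eqref{eq:sum}, the expression in the proposition, multiplied by $[H:K]$, is divisible by $p^m$. As $m$ is arbitrary, it is zero.
\end{proof}

\subsection{Galois groups}
Let $\cG$ be the absolute Galois group of $\Omega(E_1[p^\infty])$, and let $\cG'$ be its closed commutator subgroup. Both are normal in $G_\Q$. The cocycles $c$, $x$ and $y$ are homomorphisms on $\cG$, so they vanish on $\cG'$. In particular, $\cG'$ acts trivially on $W$, and $\tilde x=\xi$ is a homomorphism $\cG'\to T_2$.

\begin{lem}\label{lem:galois}
Suppose that $c\ne0$.
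\begin{enumerate}
\item[(a)] There is $g\in\tau G_\Omega$ with $\tr(g\mid V_1)\ne0$.
\item[(b)] The homomorphisms $y|_\cG$ and $\xi|_{\cG'}$ are non-zero.
\item[(c)] Let $s$ be either of these homomorphisms, and let $g\in G_\Q\smallsetminus G_K$. Then the elements $s(\gamma)+s(g\gamma g^{-1})$ span $V_2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the image of $G_\Q$ on the sum of the two Tate modules. By Faltings' theorems and \eqref{isog}, it is reductive, and $V_1$, $V_2$ and $V$ are semisimple $\mathfrak g$-modules without invariants. By \eqref{cm} and Serre's theorem, its first projection is $\mathfrak{gl}_2$.

(a) The kernel of the second projection is an ideal of $\mathfrak{sl}_2$. If it were zero, both projections would be isomorphisms onto $\mathfrak{gl}_2$ with the same trace, and $V$ would have invariants. So the kernel is $\mathfrak{sl}_2$. The field $\Omega$ is solvable over $\Q(E_2[p^\infty])$, so $G_\Omega$ has open image in $\SL_2(\Z_p)$. This image spans the matrix algebra, and (a) follows.

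(b) By Hochschild--Serre, $H^1(\mathfrak g,\cdot)$ vanishes on $V_1$, $V_2$ and $V$. By Lazard's comparison, the classes $x$, $y$ and $c$ therefore stay non-zero over $H(E_1[p^\infty],E_2[p^\infty])$. The Galois group of $\Omega(E_1[p^\infty])$ over this field embeds in a power of $\Z_p(1)$, which has weight $-2$. Since $V_i$ and $V$ have weights $-1$ and $0$, all three classes stay non-zero on $\cG$.

The span of $(c,x)(\cG)$ in $V\oplus V_1$ is $G_H$-stable. By weights, it is the direct sum of its two projections. The first projection is non-zero and the second is $V_1$. On the other hand,
\[
\xi([\gamma,\gamma'])=c(\gamma)x(\gamma')-c(\gamma')x(\gamma)\qquad(\gamma,\gamma'\in\cG).
\]
The right-hand side is bilinear, and it does not vanish on that direct sum. So $\xi|_{\cG'}\ne0$.

(c) The map $s$ is $G_K$-equivariant for a twist $V_2(\chi^{\pm1})$. Since $g$ inverts $\chi$, the map $s'(\gamma)=g^{-1}s(g\gamma g^{-1})$ is equivariant for the opposite twist. By the choice of $K$, both twists are absolutely irreducible. They are not isomorphic, as $\chi^4\ne1$. So the values of $(s,s')$ span $V_2\oplus V_2$, and those of $s+gs'$ span $V_2$.
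\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $c\ne0$, and choose $g$ as in Lemma~\ref{lem:galois}(a). For $\gamma\in\cG$, the element $\gamma g$ has the same properties, and
\[
y((\gamma g)^2)=y(\gamma)+y(g\gamma g^{-1})+y(g^2).
\]
By Lemma~\ref{lem:galois}(c), we may therefore assume that $y(g^2)\ne0$.

Now let $\gamma\in\cG'$. Replacing $g$ by $\gamma g$ changes neither its action on $W$ nor $y(g^2)$. It adds $\xi(\gamma)+\xi(g\gamma g^{-1})\in V_2$ to $\tilde x(g^2)$. As $g^2$ is trivial on $V_2$ and $\det(g\mid V_1)=-1$, the operator $R_g(g^2)$ acts on $V_2$ by the scalar $R_g(1)=-\tr(g\mid V_1)^2\ne0$. Subtracting the identities of Proposition~\ref{prop:koly} for $g$ and for $\gamma g$, we find
\[
e\bigl(\xi(\gamma)+\xi(g\gamma g^{-1}),\ g\,y(g^2)\bigr)=0\quad\text{for all }\gamma\in\cG'.
\]
This contradicts Lemma~\ref{lem:galois}(c). Hence $c=0$, which proves (1).

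For (2), note that $M$ and $V$ have no Galois invariants. Poitou--Tate duality and the Euler characteristic formula then give
\[
\dim H^1_f(\Q,M)-\dim H^1_f(\Q,V)=\dim D_{\rm dR}(M)/\mathrm{Fil}^0-\dim M^{\tau=1}=3-2=1 .
\]
Finally, the kernel in (3) is dual to the space of classes in $H^1(G_{\Q,\Sigma},V)$ that are trivial at all primes of $\Sigma$. This space is contained in $H^1_f(\Q,V)=0$.
\end{proof}

\end{document}
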